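\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\alph{enumi})}

\newcommand{\Rl}{\mathbb{R}}
\newcommand{\Cl}{\mathbb{C}}
\newcommand{\Zl}{\mathbb{Z}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\SF}{\mathcal{S}}
\newcommand{\No}{\mathsf{N}}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}

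\title{Phase shifts and the existence of local observables\\ in integrable quantum field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inverse scattering problem for one species of massive particles in two space-time dimensions is considered for arbitrary factorizing S-matrices without bound states. No regularity assumption is made. It is shown that the wedge algebras generated by the Zamolodchikov--Faddeev fields contain a non-trivial observable localized in some bounded region if and only if the phase shift grows at most linearly in the squared center of mass energy. Under this condition, modular nuclearity holds at large distances, and one obtains an asymptotically complete local theory with the prescribed S-matrix. Otherwise, the algebras of all double cones are trivial. Explicit examples of both kinds are given.
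\end{abstract}

\section{Introduction}

Unitarity, crossing symmetry and analyticity are the properties by which one usually recognizes the S-matrix of a local quantum field theory. To what extent they allow one to reconstruct local observables is an old question. It takes a particularly definite form for integrable models in two dimensions. For a single neutral massive particle without bound states, a factorizing S-matrix is described by one function $S$ of the rapidity difference, and the three properties say that $S$ is a symmetric inner function on the physical strip.

There are two main ways of proceeding from such a function to a field theory. In the form factor program \cite{Smirnov}, one determines matrix elements of local fields and then has to sum a series, which is difficult already for the two-point functions of the Sinh-Gordon model \cite{Kozlowski}. In the operator-algebraic approach proposed by Schroer \cite{Schroer}, one first constructs fields localized in wedges. This can be done for every scattering function \cite{L03}. Observables in a double cone are then defined by intersecting two wedge algebras, and the problem is to decide whether these intersections contain anything but multiples of the identity. Buchholz and Lechner showed that the modular nuclearity condition is sufficient for this \cite{BL}.

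Modular nuclearity is known for $S=\pm1$ \cite{BL,L05}. It is also known, at large distances, for \emph{regular} scattering functions with $S(0)=-1$, by the work of Lechner \cite{L08} and the revised estimates of Alazzawi and Lechner \cite{AL}. Regularity means that $S$ is bounded and analytic in a strip larger than the physical one. It excludes sequences of resonances approaching the real axis. It also excludes the function $e^{ia\sinh\te}$, which arises on non-commutative Minkowski space \cite{GL} and from the $T\bar T$ deformation \cite{SZ}; for this function, Grosse and Lechner pointed out that local observables might be absent. Triviality of local algebras has been proved in other situations, namely for free products \cite{LTU}, for deformed chiral theories \cite{LSc}, and for certain twists of norm less than one \cite{CL}. To our knowledge, no massive scattering function was known to lead to a model without any local observables.

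In this article, we decide the existence question for all scattering functions. Writing $S(\te)=S(0)e^{2i\delta(\te)}$, we show in Theorem~\ref{thm:main} that non-trivial observables exist in some double cone if and only if
\begin{equation}\label{eq:kappa}
 \kappa:=\sup_{\te\in\Rl}\frac{|\delta(\te)|}{\cosh\te}<\infty\,.
\end{equation}
Equivalently, the number of resonances with mass below $M$ has to be $O(M^2)$. Their widths and the sign of $S(0)$ play no role. Moreover, as soon as there is one non-trivial local observable, the vacuum is cyclic for all large double cones, and the model solves the inverse scattering problem for $S$.

The models are recalled in Section~\ref{sec:models}. In Section~\ref{sec:crossing}, we describe wedge-local operators by crossing relations between the coefficients of their normal ordered expansions. This description is due to Lechner \cite{L08} and to Bostelmann and Cadamuro \cite{BC13,BC15}; we derive the version with operator norm bounds that is needed here.

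Sufficiency of \eqref{eq:kappa} is proved in Section~\ref{sec:nuclear}. Since we cannot leave the physical strip, we replace the usual Cauchy estimates by a sampling inequality, which recovers the norm of a wave function from its values at the solutions of the Bethe equations. It is an approximate version, in several variables, of Clark's formula for model spaces \cite{Clark}, and is related to the description of finite volume form factors in \cite{PT}. Modular nuclearity is thereby reduced to counting partitions.

Necessity is proved in Section~\ref{sec:trivial}. A local observable commutes with products of operators localized to its left and to its right, and therefore with their limits. Such limits were used by Bostelmann, Lechner and Morsella \cite[Sec.~4.3]{BLM} to show that the local observables of certain chiral models are even, and by Lechner and Scotford \cite{LSc} to prove triviality. In both cases the limit is taken along dilations, which are not available in a massive theory. We use instead operators creating a growing number of particles, and average over many of them, as in the factoriality proof for $q$-Gaussian algebras \cite{BKS}. If \eqref{eq:kappa} fails, these averages converge to the projection onto the vacuum.

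The criterion is assembled and illustrated in Section~\ref{sec:criterion}, and its scope is discussed in Section~\ref{sec:conclusions}.

\section{Integrable models with general scattering functions}\label{sec:models}

\subsection{Phase shifts and zeros}

We choose units in which the particle has mass one.

\begin{definition}{\bf (Scattering functions)}
By $\SF$ we denote the set of functions $S$ which are analytic for $0<\im\zeta<\pi$, bounded and continuous on the closure of this strip, and whose boundary values obey
\[
 |S(\te)|=1\,,\qquad S(-\te)=S(\te+i\pi)=S(\te)^{-1}\,,\qquad\te\in\Rl\,.
\]
The phase shift of $S\in\SF$ is the continuous real function $\delta$ with $\delta(0)=0$ and $S=S(0)e^{2i\delta}$ on $\Rl$.
\end{definition}

We fix $S\in\SF$ throughout. Then $S(0)=\pm1$ and $|S|\le1$ in the strip, and $S$ extends analytically to a neighborhood of the closed strip by reflection. Consequently $\delta$ is odd, real analytic and non-decreasing. The zeros of $S$ have no accumulation point in the closed strip and are symmetric under $\zeta\mapsto-\bar\zeta$ and $\zeta\mapsto i\pi-\zeta$. Zeros are always taken in the strip and counted with multiplicity.

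\begin{lemma}\label{lem:zeros}
Let $0<\rho<1$. The following are equivalent.
\begin{enumerate}
\item The constant $\kappa$ in \eqref{eq:kappa} is finite.
\item The number of zeros with $|\re\zeta|\le\beta$ is $O(e^\beta)$ as $\beta\to\infty$.
\item The number $N_\rho(\beta)$ of zeros with $|\zeta-\beta|<\rho$ is $O(e^\beta)$ as $\beta\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
As a function of $e^\zeta$, $S$ is inner in the upper half plane, and its singular measure is supported in $\{0,\infty\}$. With $\te_a+i\la_a$ the zeros of $S$, the canonical factorization therefore gives
\begin{equation}\label{eq:poisson}
 2\delta'(\te)=c_+e^\te+c_-e^{-\te}+\sum_a\frac{\sin\la_a}{\cosh(\te-\te_a)-\cos\la_a}\,,\qquad c_\pm\ge0\,.
\end{equation}
Each term of the sum has integral at most $2\pi$ over $\Rl$. If $\la_a\le\frac\pi2$, its integral over $|\te-\te_a|\le1$ is at least $1$. By the symmetry of the zeros, a) implies b), and b) clearly implies c).

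Evaluating \eqref{eq:poisson} at $\te=0$ shows $\sum_a\sin\la_a/\cosh\te_a<\infty$. For a zero at distance at least $\rho/2$ from $\te$, the denominator in \eqref{eq:poisson} is at least $c_\rho\cosh(\te-\te_a)\ge c_\rho e^{-|\te|}\cosh\te_a$, with $c_\rho>0$. Hence
\[
 \delta(\beta+\rho/2)-\delta(\beta-\rho/2)\le C_\rho e^\beta+\pi N_\rho(\beta)\,,\qquad\beta\ge0\,.
\]
Summing over adjacent intervals, we see that c) implies a).
\end{proof}

\subsection{Wedge algebras and local observables}

For tuples $x,y$ and a number $t$, we write $x+t$ for the tuple with entries $x_i+t$, $\check x$ for the reversed tuple, and $S(y-x):=\prod_{i,j}S(y_j-x_i)$. Permutations $\tau$ of $n$ letters are represented unitarily on $L^2(\Rl^n)$ by
\begin{equation}\label{eq:Dn}
 (D_n(\tau)F)(\te)=\prod_{i<j,\ \tau(i)>\tau(j)}S(\te_{\tau(i)}-\te_{\tau(j)})\cdot F(\te_{\tau(1)},\dots,\te_{\tau(n)})\,.
\end{equation}
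The mean $P_n$ over this representation projects onto the space $\Hil_n$ of \emph{$S$-symmetric} functions. These satisfy $\Psi(x,y)=S(y-x)\Psi(y,x)$ for every division of the variables into two tuples. We put $\Hil=\bigoplus_{n\ge0}\Hil_n$, with $\Hil_0=\Cl\Om$, and denote the subspace of finite particle number by $\DD$.

The Hamiltonian $H$ multiplies by $E(\te)=\sum_j\cosh\te_j$, and the translation $T_r$ by a distance $r$ to the left multiplies by $\exp(ir\sum_j\sinh\te_j)$. The conjugation $(JF)(\te)=\overline{F(\check\te)}$ commutes with $P_n$ and $H$. We also use the self-adjoint operators $K_j=i\partial/\partial\te_j$, their sum $K$, and partial sums such as $K_{>k}=\sum_{j>k}K_j$. The notation $H_{\le k}$, $H_{>k}$ is analogous.

A vector $F$ belongs to $\dom e^{\la K_{>k}}$, $\la>0$, if and only if $t\mapsto F(x,y+t)$, with $x\in\Rl^k$, extends to a bounded continuous $L^2$-valued function on $0\le\im t\le\la$ which is analytic in the interior. Its value at $t=i\la$ is $e^{\la K_{>k}}F$. Multiplication by a function which continues in the same way, with modulus at most one, preserves this domain and does not increase $\|e^{\la K_{>k}}F\|$. This applies to $e^{-rH}$ and $e^{-rH_{>k}}$ if $r\ge0$ and $\la\le\frac\pi2$.

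For $g\in L^2(\Rl)$ and $\chi\in\Hil_q$, let
\[
 z'^\dagger(g)\chi=\sqrt{q+1}\,P_{q+1}(\chi\otimes g)\,,\qquad
 (z'(g)\chi)(x)=\sqrt q\int g(t)\chi(x,t)\,dt\,.
\]
The two wedge-local fields are $\phi'(f)=z'^\dagger(f^+)+z'(f^-)$ and $\phi(f)=J\phi'(\overline{f(-\,\cdot)})J$. Here $f$ is a Schwartz function on $\Rl^2$, and
\[
 f^\pm(\te)=\frac1{2\pi}\int f(x)\,e^{\pm i(x_0\cosh\te-x_1\sinh\te)}\,d^2x\,.
\]
The following facts hold for all $S\in\SF$, see \cite{L03} and \cite[Lemma~2.1, Prop.~3.1]{BL}. For real $f$, both fields are essentially self-adjoint on $\DD$. Let $\M$ be the von Neumann algebra generated by the $e^{i\phi(f)}$ with $f$ real and supported in the left wedge $\{x_1<-|x_0|\}$. Then $\M$ is a factor, and $\M'$ is generated by the $e^{i\phi'(f)}$ with $f$ real and supported in the right wedge. The vector $\Om$ is cyclic and separating for $\M$, with modular conjugation $J$ and modular operator $\Delta=e^{2\pi K}$.

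The algebra of a double cone is the intersection of the two translates of $\M$ and $\M'$ belonging to the wedges which define it. This gives a local, Poincar\'e covariant net. The algebras $\M_r:=T_r\M T_r^*$ decrease with $r$, and every double cone algebra is contained in one of the double cone algebras
\[
 \A(s,t):=\M_s\cap\M_t'\,,\qquad s<t\,.
\]
\emph{Modular nuclearity} at distance $r>0$ means that the map
\begin{equation}\label{eq:Xi}
 \Xi(r):\M\to\Hil\,,\qquad \Xi(r)A:=\Delta^{1/4}T_rA\Om=e^{-rH}e^{\frac\pi2K}A\Om\,,
\end{equation}
is a sum of maps of rank one with summable norms.

\section{Wedge-local operators and crossing relations}\label{sec:crossing}

Let $a:L^2(\Rl^l)\to L^2(\Rl^k)$ be bounded, with $a=P_kaP_l$. The associated normal ordered monomial $\No(a)$ vanishes on $\Hil_q$ for $q<l$, and is otherwise given by
\begin{equation}\label{eq:N}
 \No(a)\chi=c_{k,l,j}\,P_{k+j}(a\otimes1_j)\chi\,,\qquad\chi\in\Hil_{l+j}\,,\qquad c_{k,l,j}^2=\binom{k+j}{j}\binom{l+j}{j}\,.
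\end{equation}
It leaves $\DD$ invariant. Denoting adjoints restricted to $\DD$ by a dagger, we have $\No(a)^\dagger=\No(a^*)$.

\begin{definition}{\bf (Crossing families)}
A crossing family of degree $n$ is a tuple $b=(b_0,\dots,b_n)$ of bounded operators $b_l:L^2(\Rl^l)\to L^2(\Rl^{n-l})$ with $b_l=P_{n-l}b_lP_l$, such that
\begin{equation}\label{eq:cross}
 \ip{\xi\otimes e^{\pi K}u}{b_l\eta}=\ip{\xi}{b_{l+1}(\eta\otimes\bar u)}
\end{equation}
for $0\le l<n$, all $\xi\in L^2(\Rl^{n-l-1})$, $\eta\in L^2(\Rl^l)$, and $u\in\dom e^{\pi K}\subset L^2(\Rl)$. We call $\psi=b_01\in\Hil_n$ the wave function of $b$, and put
\[
 \|b\|:=\max_l\|b_l\|\,,\qquad W(b):=\sum_{l=0}^n\binom nl^{1/2}\No(b_l)\,.
\]
\end{definition}

\begin{proposition}\label{prop:cross}\hfill
\begin{enumerate}
\item For $A\in\M$ and $n\ge0$, the component $(A\Om)_n$ is the wave function of a crossing family $b$ with $\|b\|\le2^{n/2}\|A\|$.
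\item For every crossing family $b$, the operator $W(b)$ commutes weakly with $\M'$, that is,
\begin{equation}\label{eq:weak}
 \ip{W(b)^\dagger\chi'}{B\chi}=\ip{\chi'}{BW(b)\chi}\,,\qquad B\in\M',\quad\chi,\chi'\in\DD\,.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Both parts rest on one commutator formula. If $F\in\Hil_k\otimes\Hil_j$, sorting the permutations according to the position of the last variable $t$ gives
\[
 (P_{k+j}F)(\cdot,t)=\frac{j}{k+j}\,P_{k+j-1}F(\cdot,t)+\frac{k}{k+j}\,P_{k+j-1}\big[(x,y)\mapsto S(t-y)F(x,t,y)\big]\,,
\]
with $x\in\Rl^{k-1}$, $y\in\Rl^j$. We insert this in $z'(g)\No(a)\chi$, $\chi\in\Hil_{l+j}$. Since $jc_{k,l,j}=\sqrt{(k+j)(l+j)}\,c_{k,l,j-1}$, the first term yields $\No(a)z'(g)\chi$. Since $\sqrt k\,c_{k,l,j}=\sqrt{k+j}\,c_{k-1,l,j}$, the second term yields the first of the formulas
\begin{equation}\label{eq:comm}
 [z'(g),\No(a)]=\No\big(z'(gS(\cdot-y))\,a\big)\,,\qquad
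 [\No(a),z'^\dagger(g)]=\No\big(a\,z'^\dagger(gS(y-\cdot))\big)\,.
\end{equation}
The other one follows by taking adjoints. On the right, the operator inside $\No$ depends on the $j$ spectator variables $y$ of \eqref{eq:N}.

Now let $g\in\dom e^{\pi K}$, $\tilde g=e^{\pi K}g$, and $\phi'[g]:=z'(g)+z'^\dagger(\tilde g)$. By crossing symmetry, $g_y:=gS(\cdot-y)$ lies in the same domain, and $e^{\pi K}g_y=\tilde gS(y-\cdot)$. So for any coefficients $a_{k,l}:\Hil_l\to\Hil_k$, we have, as forms on $\DD$,
\begin{equation}\label{eq:defect}
 \Big[\phi'[g],\sum_{k,l}\No(a_{k,l})\Big]=\sum_{k,l}\No(\partial_{k,l}(g_y))\,,\qquad
 \partial_{k,l}(g):=z'(g)a_{k+1,l}-a_{k,l+1}z'^\dagger(\tilde g)\,.
\end{equation}
The component $\Hil_l\to\Hil_k$ of the right hand side is $\partial_{k,l}(g)$ plus terms involving $\partial_{k-j,l-j}(g_y)$, $j\ge1$. By induction, the commutator vanishes for all $g$ if and only if all $\partial_{k,l}(g)$ do. Put $u=\overline{\tilde g}$, so that $e^{\pi K}u=\bar g$, and use $(n-l)\binom nl=(l+1)\binom n{l+1}$. The condition then says that $b_l=\binom nl^{-1/2}a_{n-l,l}$ is a crossing family for each $n$.

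If $f$ is supported in the right wedge, then $\phi'(f)=\phi'[f^-]$. These functions $f^-$ form a subspace of $\dom e^{\pi K}$ which is dense in $L^2(\Rl)$ and invariant under $e^{itK}$, and hence a core.

a) Let $A_{k,l}:\Hil_l\to\Hil_k$ be the components of $A$, and put
\[
 a_{k,l}:=\sum_j(-1)^j\binom kj^{1/2}\binom lj^{1/2}P_k(A_{k-j,l-j}\otimes1_j)P_l\,.
\]
Then $a_{n,0}1=(A\Om)_n$, and $\|a_{k,l}\|\le2^{(k+l)/2}\|A\|$ by the Cauchy--Schwarz inequality. The identity $\binom kj\binom{k-j}i=\binom k{i+j}\binom{i+j}i$ and the binomial theorem show $A=\sum_{k,l}\No(a_{k,l})$ as a form on $\DD$. This form commutes with $\phi'[g]$ for $g$ in the above core, and so for all $g\in\dom e^{\pi K}$. The claim follows.

b) By \eqref{eq:defect}, $W(b)$ commutes on $\DD$ with $\phi'(f)$ for $f$ supported in the right wedge. Both operators are continuous on the Fr\'echet space of vectors with $\sum_qc^q\|\chi_q\|<\infty$ for all $c>0$. In view of the bound $\|\phi'(f)^j\chi_q\|\le C_f^j\,2^{(q+j)/2}\sqrt{j!}\,\|\chi_q\|$, the exponential series of $i\phi'(f)$ converges in this space. Thus \eqref{eq:weak} holds for products of the unitaries generating $\M'$, and extends to $\M'$ by linearity and weak continuity.
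\end{proof}

\begin{lemma}\label{lem:family}
Let $b$ be a crossing family of degree $n$ with wave function $\psi$, and $0\le l\le n$.
\begin{enumerate}
\item $\ip{\xi\otimes e^{\pi K}u}{\psi}=\ip{\xi}{b_lJu}$ for $\xi\in L^2(\Rl^{n-l})$ and $u\in\dom e^{\pi K}\subset L^2(\Rl^l)$.
\item The vector $\hat\psi:=e^{\frac\pi2K}\psi$ exists, and $\|\hat\psi\|\le\|b\|$. The tuple $(b_n^*,\dots,b_0^*)$ is a crossing family, and the corresponding vector for it is $J\hat\psi$.
\item For $\eta\in L^2(\Rl^l)$, the vector $b_l\eta$ is the wave function of a crossing family of degree $n-l$ and norm at most $\|b\|\|\eta\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) For product vectors $u$, this follows by iterating \eqref{eq:cross}, and these vectors span a core.

b) Part a) with $l=n$ gives $e^{\pi K}\psi=Jb_n^*1$, and so $\|\hat\psi\|^2=\ip\psi{e^{\pi K}\psi}\le\|b\|^2$. Conjugating \eqref{eq:cross} and replacing $u$ by $\overline{e^{\pi K}u}$ shows that the adjoint tuple is a crossing family. Its wave function is $Je^{\pi K}\psi$, and $JKJ=-K$ gives the last claim.

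c) Take the operators $b_{l+j}(\eta\otimes\,\cdot\,)$, $0\le j\le n-l$.
\end{proof}

\section{Modular nuclearity}\label{sec:nuclear}

\subsection{Sampling at Bethe roots}

For $n\ge1$, let $\KK_n$ be the Hilbert space of those $\Psi\in\Hil_n$ for which
\[
 \|\Psi\|_\KK^2:=\sum_{k=0}^n\Big(\|e^{\frac\pi4K_{>k}}\Psi\|^2+\|e^{\frac\pi4K_{>k}}J\Psi\|^2\Big)
\]
is finite. We have $\|\Psi\|\le\|\Psi\|_\KK$, and $e^{-rH}$ is a contraction on $\KK_n$ for $r\ge0$.

Given $L>0$, define $Q:\Rl^n\to\Rl^n$ by
\[
 Q_i(\te):=L\te_i+2\sum_{j=1}^n\delta(\te_i-\te_j)\,.
\]
As in the work of Yang and Yang \cite{YY}, $Q$ is the gradient of a convex function, whose Hessian $Q'$ is bounded below by $L$ because $\delta'\ge0$. So $Q$ is a diffeomorphism of $\Rl^n$, and it commutes with permutations. We call the points of $Q^{-1}(2\pi\Zl^n)$ \emph{Bethe roots}.

\begin{lemma}\label{lem:sampling}
Let $\Psi\in\KK_n$.
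\begin{enumerate}
\item $\Psi$ is a continuous function.
\item For almost all $\alpha\in\Rl^n$, the sum
\[
 h_\Psi(\alpha):=(2\pi)^n\sum_{\te:\ Q(\te)\in\alpha+2\pi\Zl^n}\frac{|\Psi(\te)|^2}{\det Q'(\te)}
\]
satisfies $\big|h_\Psi(\alpha)-\|\Psi\|^2\big|\le\eps\|\Psi\|_\KK^2$, where $\eps=\coth^n(\pi L/16)-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) $\Psi$ lies in the domains of $e^{\frac\pi4K_n}$ and $e^{-\frac\pi4K_1}$. By $S$-symmetry, for each $j$ and either sign, $\Psi$ is therefore the product of a smooth function and an element of $\dom e^{\pm\frac\pi4K_j}$. Let $s_+=\max(s,0)$. Since $1+(s+t)_+\le(1+s_+)(1+|t|)$, multiplication by functions in $C_0^\infty(\Rl^n)$ preserves the domain of every power of $1+(\pm K_j)_+$. Thus for $\omega\in C_0^\infty(\Rl^n)$, the function $\omega\Psi$ is in the domain of all powers of all $K_j$, and hence smooth.

b) The function $h_\Psi$ is periodic and locally integrable, with Fourier coefficients
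\[
 I(\mu)=\int|\Psi(\te)|^2e^{i\mu\cdot Q(\te)}\,d^n\te\,,\qquad\mu\in\Zl^n\,.
\]
As $I(0)=\|\Psi\|^2$, it suffices to show
\begin{equation}\label{eq:fourier}
 |I(\mu)|\le e^{-\pi L|\mu|_1/8}\,\|\Psi\|_\KK^2\,,\qquad|\mu|_1=\sum_j|\mu_j|\,,
\end{equation}
and to sum over $\mu\neq0$. Now $|I(\mu)|$ is invariant under permutations and under $\mu\to-\mu$. So we may assume that $\mu_1,\dots,\mu_k\le0<\mu_{k+1},\dots,\mu_n$ and $\sum_{j>k}\mu_j\ge\frac12|\mu|_1$. Write $\te=(x,y)$ with $x\in\Rl^k$. Then
\begin{gather*}
 \overline{\Psi(x,y)}=S(y-x)^{-1}\,\overline{\Psi(y,x)}=S(y-x)^{-1}(J\Psi)(\check x,\check y)\,,\\
 e^{i\mu\cdot Q(\te)}=\pm e^{iL\mu\cdot\te}\prod_{i<j}S(\te_j-\te_i)^{\mu_j-\mu_i}\,.
\end{gather*}
Up to a phase factor which is invariant under $y\to y+t$, the integrand of $I(\mu)$ is therefore
\[
 \Psi(x,y)\,(J\Psi)(\check x,\check y)\;e^{iL\mu\cdot\te}\prod_{i\le k<j}S(\te_j-\te_i)^{\mu_j-\mu_i-1}\,.
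\]
All exponents in the product are non-negative. After replacing $y$ by $y+t$, the integral is thus analytic for $0<\im t<\frac\pi4$ and continuous up to the boundary. It is constant for real $t$, and evaluating it at $t=i\pi/4$ gives \eqref{eq:fourier}.
\end{proof}

So far $S$ was arbitrary. The growth condition enters only through the number of Bethe roots.

\begin{proposition}\label{prop:trace}
Let $\kappa<\infty$ and $r\ge r_0:=48^2+48\sqrt\kappa$. Then for every $n\ge1$, the operator $e^{-rH}:\KK_n\to\Hil_n$ has trace norm at most $e^{-rn/2}$.
\end{proposition}
\begin{proof}
Fix an integer $j\ge n$ and choose $L=8rj$. The constant in Lemma~\ref{lem:sampling} then satisfies $\eps\le6ne^{-\pi rj}\le e^{-2rj}$. Suppose that $\|\Psi\|_\KK\le1$ and that $\Psi$ vanishes at all Bethe roots with $E(\te)\le j$. Let $h_{\rm low}(\alpha)$ be the part of the sum $h_\Psi(\alpha)$ coming from the compact set $\{E\le j\}$. By continuity of $\Psi$, it tends to zero as $\alpha\to0$. Applying the lemma to $e^{-rH}\Psi$ and to $\Psi$, we find for almost all $\alpha$
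\[
 \|e^{-rH}\Psi\|^2\le\eps+h_{\rm low}(\alpha)+e^{-2rj}h_\Psi(\alpha)\le\eps+h_{\rm low}(\alpha)+e^{-2rj}(1+\eps)\,.
\]
Hence
\begin{equation}\label{eq:small}
 \|e^{-rH}\Psi\|\le2e^{-rj}\,.
\end{equation}

We count the linear conditions imposed on $\Psi$. By $S$-symmetry, one root from each permutation orbit suffices. For a root with $Q(\te)=2\pi\nu$ and $E(\te)\le j$, we have
\[
 2\pi|\nu|_1\le L\sum_i|\te_i|+2\kappa\sum_{i,l}\cosh(\te_i-\te_l)\le LE(\te)+2\kappa E(\te)^2\,,
\]
so that $|\nu|_1\le R:=(4r+\kappa)j^2/\pi$. The orbit is determined by the positive and the negative entries of $\nu$, that is, by two partitions of size at most $R$. The number of such partitions is at most
\[
 \inf_{t>0}\,e^{tR}\prod_{l\ge1}(1-e^{-tl})^{-1}\le\inf_{t>0}\,e^{tR+\pi^2/(6t)}=e^{\pi\sqrt{2R/3}}\,.
\]
So there are at most $\exp(6j\sqrt{r+\kappa})\le e^{rj/8}$ conditions, where we used $r\ge r_0$.

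By \eqref{eq:small} and the minimax principle, the singular values $s_1\ge s_2\ge\dots$ of our operator satisfy $s_p\le2e^{-rj}$ whenever $j\ge n$ and $p>e^{rj/8}$. Moreover, $s_p\le e^{-rn}$ for all $p$, since $H\ge n$ on $\Hil_n$. Therefore
\[
 \sum_ps_p\le\sum_{j\ge n}2e^{-rj}e^{r(j+1)/8}\le\sum_{j\ge n}2e^{-3rj/4}\le e^{-rn/2}\,.\qedhere
\]
\end{proof}

\subsection{Estimates on wedge-local wave functions}

The norm of $\KK_n$ involves $L^2$-norms of partial analytic continuations, whereas Proposition~\ref{prop:cross} controls only operator norms. We close this gap by induction on the particle number.

\begin{lemma}\label{lem:hardy}
Let $\kappa<\infty$ and $r\ge r_0$. For every crossing family $b$ of degree $n\ge1$, the vector $e^{-rH}\hat\psi$ lies in $\KK_n$, and $\|e^{-rH}\hat\psi\|_\KK\le\sqrt{2n+2}\,\|b\|$.
\end{lemma}
\begin{proof}
Assume the statement for all degrees $1\le k<n$. By Lemma~\ref{lem:family}~b), it is enough to prove
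\begin{equation}\label{eq:goal}
 \|e^{\frac\pi4K_{>k}}e^{-rH}\hat\psi\|\le\|b\|\,,\qquad0\le k\le n\,.
\end{equation}
This is clear for $k=n$. For $k<n$, put $l=n-k$ and consider the operator
\[
 B:L^2(\Rl^l)\to\Hil_k\,,\qquad B\eta:=e^{-rH}\big(e^{-rH}e^{\frac\pi2K}b_l\eta\big)\,.
\]
If $k\ge1$, Lemma~\ref{lem:family}~c), the induction hypothesis and Proposition~\ref{prop:trace} bound its trace norm by $e^{-rk/2}\sqrt{2k+2}\,\|b\|\le\|b\|$. If $k=0$, then $B=b_n$ is a functional of norm at most $\|b\|$. In both cases $B$ is Hilbert--Schmidt, and there is $F\in L^2(\Rl^n)$ with $\|F\|\le\|b\|$ and $\ip{\xi\otimes u}F=\ip\xi{BJu}$.

Let $u\in\dom e^{\pi K}$. Lemma~\ref{lem:family}~a) gives
\[
 \ip{\xi'\otimes e^{\frac\pi2K}u}{\hat\psi}=\ip{\xi'}{e^{\frac\pi2K}b_lJu}\,,
\]
first for $\xi'\in\dom e^{\frac\pi2K}$, and then for all $\xi'$ by continuity. Taking $\xi'=e^{-2rH}\xi$, we conclude that $e^{\frac\pi2K_{>k}}e^{-2rH_{\le k}}\hat\psi=F$. As $K_{>k}$ and $H_{\le k}$ act on different variables, the Cauchy--Schwarz inequality for their joint spectral measure yields
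\[
 \|e^{\frac\pi4K_{>k}}e^{-rH_{\le k}}\hat\psi\|^2\le\|\hat\psi\|\,\|F\|\le\|b\|^2\,.
\]
The remaining factor $e^{-rH_{>k}}$ does not increase this norm, which proves \eqref{eq:goal}.
\end{proof}

\begin{theorem}\label{thm:nuclear}
If $\kappa<\infty$, then $\Xi(2r)$ is nuclear for all $r\ge r_0$.
\end{theorem}
\begin{proof}
Let $n\ge1$. By Proposition~\ref{prop:cross}~a) and Lemma~\ref{lem:hardy}, the linear map $A\mapsto e^{-rH}e^{\frac\pi2K}(A\Om)_n$ from $\M$ to $\KK_n$ has norm at most $2^{n/2}\sqrt{2n+2}$. The $n$-particle component of $\Xi(2r)$ is its composition with $e^{-rH}:\KK_n\to\Hil_n$, and so has nuclear norm at most $2^{n/2}\sqrt{2n+2}\,e^{-rn/2}$. These numbers are summable, and the vacuum component has rank one.
\end{proof}

\section{Absence of local observables}\label{sec:trivial}

In this section we assume $\kappa=\infty$, and fix an arbitrary $r>0$. Our aim is to show that $\A(-r,r)$ is trivial.

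\subsection{Wave functions associated with clusters of zeros}

We call $\Psi\in\Hil_n$ \emph{admissible} if it extends analytically to a neighborhood of the tube
\[
 \mathcal T_n:=\{\zeta\in\Cl^n:\ -\tfrac\pi2\le\im\zeta_1\le\dots\le\im\zeta_n\le\tfrac\pi2\}\,,
\]
and is bounded on $\mathcal T_n$ by a square integrable function of $\re\zeta$. The functions constructed next describe one fast particle in resonance with many slow ones.

\begin{proposition}\label{prop:many}
There are a constant $C>1$, an unbounded set of integers $n$, and numbers $\eps_n>0$ with $\eps_n^{1/n}\to0$, such that for each of these $n$ there exist $d\ge\eps_n^{-2}$ admissible functions $\Psi_1,\dots,\Psi_d\in\Hil_n$ with the following properties.
\begin{enumerate}
\item $\|\sum_\alpha c_\alpha\Psi_\alpha(\cdot+i\la)\|^2\le C^2\sum_\alpha|c_\alpha|^2$ for $c\in\Cl^d$ and $|\la|\le\frac\pi2$.
\item For every division of the variables into two non-empty tuples $(x,y)$, and all $\la,\la'\in[-\frac\pi2,\frac\pi2]$ with $\la'-\la\ge\frac\pi2$, the function $\Psi_\alpha(x+i\la,y+i\la')$ has $L^2$-norm at most $\eps_n$.
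\item $\|e^{-rH}\Psi_\alpha\|\ge C^{-n}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $0<\sigma<1$ such that $\delta$ is analytic, with $|\delta|\le1$, on the disc $|u|\le4\sigma$, and put $\rho=\sigma/1000$. By Lemma~\ref{lem:zeros}, there are sequences $\beta\to\infty$ and $p\in\mathbb N$, with $pe^{-\beta}\to\infty$, such that $S$ has zeros $\zeta_1,\dots,\zeta_{4p}$ in $|\zeta-\beta|<\rho$. We put
\[
 k=\lceil e^\beta\rceil\,,\qquad n=k+1\,,\qquad\text{so that}\quad p/n\to\infty\,.
\]
We may assume that the values of $n$ are distinct, and discard finitely many of them when necessary. Constants implied by $O(\cdot)$ do not depend on $n$.

\emph{Rational functions.} Let $q(u)=\prod_{a=1}^{4p}(u+\beta-\bar\zeta_a)$. Its zeros lie in the lower half of the disc $|u|<\rho$. For $j\le2p$, let $V_j\subset L^2(\Rl)$ be the space of functions $f/q$ with $f$ a polynomial of degree less than $j$. We claim that
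\begin{equation}\label{eq:rational}
 |h(u)|\le\rho^{-1/2}\,100^{-p}\,(\sigma/|u|)^{2p}\,\|h\|\,,\qquad h\in V_{2p}\,,\quad u\in\Cl\,,\quad|u|\ge\sigma\,.
\end{equation}
Indeed, for $h=f/q$ we have $\|f\|_{L^2(-\rho,\rho)}\le(2\rho)^{4p}\|h\|$. The Legendre polynomial of degree $j$ is bounded by $(3|z|)^j$ for $|z|\ge1$, by Laplace's integral. Expanding $f$ in these polynomials gives
\[
 |f(u)|\le2p\,(2\rho)^{-1/2}(3|u|/\rho)^{2p}\,\|f\|_{L^2(-\rho,\rho)}\,.
\]
Together with $|q(u)|\ge(|u|/2)^{4p}$, this shows $|h(u)|\le\sqrt2\,p\,\rho^{-1/2}(48\rho/|u|)^{2p}\|h\|$, which implies \eqref{eq:rational}. In particular, the $L^2$-norms of $h$ on $\Rl\setminus[-\sigma,\sigma]$ and on horizontal lines with $|\im u|\ge1$ are $O(100^{-p})\|h\|$.

\emph{Definition of $\Psi_\alpha$.} Let $w_1,\dots,w_d$ be an orthonormal basis of the symmetric (if $S(0)=1$) or antisymmetric (if $S(0)=-1$) part of $V_p^{\otimes k}$. Then $d\ge\binom pk\ge(p/k)^k$. With $\Pi$ the orthogonal projection onto $V_{2p}$, put
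\[
 Y(u):=\exp\Big(i\sum_{i<j}\delta(u_i-u_j)\Big)\,,\qquad v_\alpha:=\Pi^{\otimes k}(Yw_\alpha)\,.
\]
For $v\in L^2(\Rl^k)$, define
\[
 (\Gamma v)(\te):=e^{-(\te_n-\beta)^2}\,v(u_1,\dots,u_k)\,,\qquad u_j=\te_n-\te_j-\beta\,.
\]
Then $\Gamma$ is a fixed multiple of an isometry into $L^2(\Rl^n)$. We set $\Psi_\alpha:=P_n\Gamma v_\alpha$.

To see that $\Psi_\alpha$ is admissible, consider a term $D_n(\tau)\Gamma v$ with $v$ a product of functions in $V_{2p}$, and let $s=\tau(n)$. All factors $S$ in \eqref{eq:Dn} have the form $S(\te_j-\te_i)$, $j>i$, and are analytic and bounded by one on $\mathcal T_n$. For each $j\ne s$ there is also a factor $h(u)$, with $h\in V_{2p}$ and $u=\te_s-\te_j-\beta$. If $j<s$, then $\im u\ge0$ on $\mathcal T_n$, and $h$ has no poles there. If $j>s$, then $-\pi\le\im u\le0$. But in this case \eqref{eq:Dn} contains the factor $S(\te_j-\te_s)=S(-u-\beta)$, which cancels the poles of $h$ because $S$ vanishes at the points $-\bar\zeta_a$. In both cases we obtain an analytic function bounded by a multiple of $(1+|\re u|)^{-1}$. Together with the Gaussian, this gives the required majorant.

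\emph{Properties a) and b).} A common shift of all variables affects only the Gaussian, and $\|\sum c_\alpha v_\alpha\|^2\le\sum|c_\alpha|^2$. This proves a). In the situation of b), in each term $D_n(\tau)\Gamma v_\alpha$ at least one argument of $v_\alpha$ has imaginary part $\pm(\la'-\la)$, and every other argument is either real or has this same imaginary part. The shift $h\mapsto h(\cdot\pm i(\la'-\la))$ has norm $O(100^{-p})\le1$ as a map $V_{2p}\to L^2(\Rl)$. So each term has norm $O(100^{-p})$, and the same holds for their mean. We let $\eps_n$ be the maximum of this bound and $d^{-1/2}$. Then $\eps_n^{1/n}\to0$ because $p/n\to\infty$.

\emph{Property c).} We first show that $v_\alpha$ is close to $Yw_\alpha$. Let $\mathbf 1$ be the characteristic function of $[-\sigma,\sigma]^k$. By \eqref{eq:rational}, $\|w_\alpha-\mathbf 1w_\alpha\|=O(k100^{-p})$. Fix $i$, and fix the variables $u_j\in[-\sigma,\sigma]$, $j\ne i$. As a function of $u_i$, $Y$ is analytic and bounded by $e^k$ for $|u_i|\le3\sigma$. Its Taylor polynomial $Y_i$ of degree $p-1$ at the origin therefore satisfies
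\[
 |Y-Y_i|\le2e^k3^{-p}\quad(|u_i|\le\sigma)\,,\qquad|Y_i|\le2e^k(|u_i|/\sigma)^p\quad(|u_i|\ge\sigma)\,.
\]
With \eqref{eq:rational}, we get $\|(Y-Y_i)h\|=O(e^k3^{-p})\|h\|$ for $h\in V_p$. On the other hand, $Y_ih\in V_{2p}$. Integrating over the other variables and writing $\Pi_i$ for $\Pi$ acting on $u_i$, we find $\|(1-\Pi_i)Yw_\alpha\|=O(ke^k3^{-p})$. As the $\Pi_i$ are commuting projections, it follows that
\begin{equation}\label{eq:close}
 \|v_\alpha-\mathbf 1Yw_\alpha\|=O(k^2e^k3^{-p})=o(1/n)\,.
\end{equation}

By the choice of $Y$ and $w_\alpha$, the function $\Phi=\Gamma(\mathbf 1Yw_\alpha)$ is $S$-symmetric in $\te_1,\dots,\te_k$. It is supported where $\te_n$ is the largest variable, and so $P_n\Phi=\Phi/n$ in this region. The region contains the set $G=\{|\te_n-\beta|\le1,\ |u_j|\le\sigma\text{ for all }j\}$, and the $L^2$-norm of $\Phi$ on $G$ is at least $\frac12$. By \eqref{eq:close}, the $L^2$-norm of $\Psi_\alpha$ on $G$ is then at least $\frac1{4n}$. Finally, $E\le k\cosh2+\cosh(\beta+1)\le7n$ on $G$. Hence $\|e^{-rH}\Psi_\alpha\|\ge e^{-7rn}/(4n)$, which gives c).
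\end{proof}

\subsection{Approximation of the vacuum projection}

Given an admissible function $\Psi$, put
\[
 \psi(\zeta):=e^{ir\sum_j\sinh\zeta_j}\,\Psi(\zeta-\tfrac{i\pi}2)\,,\qquad0\le\im\zeta_1\le\dots\le\im\zeta_n\le\pi\,,
\]
and let $b_l$ be the Hilbert--Schmidt operator with kernel $\psi(x,\check y+i\pi)$, $x\in\Rl^{n-l}$, $y\in\Rl^l$. The $S$-symmetry of $\Psi$ gives $b_l=P_{n-l}b_lP_l$, and a contour shift in one variable gives \eqref{eq:cross}. We write $W[\Psi]:=W(b)$. The exponential factor in $\psi$ has modulus at most one, and its effect on $W[\Psi]$ is a conjugation with $T_r$. By Proposition~\ref{prop:cross}~b), $W[\Psi]$ therefore commutes weakly with $\M_r'$.

The function $J\Psi$ is admissible as well, and a comparison of kernels shows $W[\Psi]^\dagger=W[J\Psi]$. Note also that the properties in Proposition~\ref{prop:many} are preserved when all $\Psi_\alpha$ are replaced by $J\Psi_\alpha$.

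\begin{lemma}\label{lem:limit}
For any functions $\Psi_\alpha$ with the properties in Proposition~\ref{prop:many}, put
\[
 Z_n:=\frac1d\sum_{\alpha=1}^d\|e^{-rH}\Psi_\alpha\|^2\,,\qquad
 X_n:=\frac1{dZ_n}\sum_{\alpha=1}^dW[\Psi_\alpha]\,JW[\Psi_\alpha]J\,.
\]
Then $X_n\chi$ and $X_n^\dagger\chi$ converge in norm to $\ip\Om\chi\Om$ for every $\chi\in\DD$.
\end{lemma}
\begin{proof}
The operator $JX_n^\dagger J$ is the $X_n$ belonging to the functions $J\Psi_\alpha$, so it suffices to consider $X_n$. Fix $\chi\in\Hil_l$, and let $n>l$. We call a quantity \emph{negligible} if it is bounded by $c^n\eps_n$ for some $c$ independent of $n$ and $\alpha$. Since $Z_n\ge C^{-2n}$, negligible quantities are $o(Z_n)$.

By property a), $\|b_0\|,\|b_n\|\le C$, and by property b), all other $b_j$ have norm at most $\eps_n$. On vectors with at most $2n$ particles, the combinatorial factors in $W(b)$ are bounded by $c^n$. So up to negligible errors, we may replace both factors $W[\Psi_\alpha]$ by $\No(b_0)+\No(b_n)$. As $n>l$,
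\[
 J\big(\No(b_0)+\No(b_n)\big)J\chi=\binom{n+l}l^{1/2}P_{n+l}(\chi\otimes J\psi_\alpha)\,.
\]

If we apply $\No(b_0)$ to this vector and average over $\alpha$, the norm of the result is at most
\[
 c^n\,\Big\|\frac1d\sum_\alpha\psi_\alpha\otimes\chi\otimes J\psi_\alpha\Big\|\le c^n\,C^2d^{-1/2}\|\chi\|\,,
\]
because $\sum_\alpha\ip{\psi_\alpha}{\cdot\,}\psi_\alpha$ has rank at most $d$ and, by property a), norm at most $C^2$. This contribution is negligible.

It remains to apply $\No(b_n)$. We take the scalar product with a unit vector $\chi'\in\Hil_l$, and sort the permutations in $P_{n+l}$ according to the number $j$ of arguments of $\chi$ which are among the first $n$ variables. By $S$-symmetry, permutations with the same $j$ give the same contribution. The result is $\sum_{j=0}^l\binom nj\binom ljI_j$, where
\[
 I_j=\int\psi_\alpha(\check x+i\pi,\check\xi+i\pi)\,\overline{\chi'(y,\eta)}\;S(y-x)\;\chi(\xi,y)\,\overline{\psi_\alpha(\check\eta,\check x)}\,,
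\]
and the integral runs over $\xi,\eta\in\Rl^j$, $x\in\Rl^{n-j}$, $y\in\Rl^{l-j}$. Admissibility and the analyticity of $S$ allow us to shift $x\to x-\frac{i\pi}2$, which gives
\[
 I_j=\int\psi_\alpha(\check x+\tfrac{i\pi}2,\check\xi+i\pi)\,\overline{\chi'(y,\eta)}\;S(y-x+\tfrac{i\pi}2)\;\chi(\xi,y)\,\overline{\psi_\alpha(\check\eta,\check x+\tfrac{i\pi}2)}\,.
\]
For $j\ge1$, property b) and the Cauchy--Schwarz inequality show $|I_j|\le\eps_n^2\|\chi\|$, so these terms are negligible. For $j=0$, we use $\psi_\alpha(\cdot+\frac{i\pi}2)=e^{-rH}\Psi_\alpha$. Altogether, $\|X_n\chi-\Theta_n\chi\|\to0$, where $\Theta_n$ multiplies by
\[
 \Theta_n(y)=\int S(y-x+\tfrac{i\pi}2)\,\mu_n(x)\,d^nx\,,\qquad
 \mu_n(x)=\frac{e^{-2rE(x)}}{dZ_n}\sum_\alpha|\Psi_\alpha(x)|^2\,.
\]

Since $\mu_n$ is a probability density, $|\Theta_n|\le1$, and $\Theta_n=1$ for $l=0$. Let $l\ge1$. The set $\{E>Mn\}$ has probability at most $C^{2n+2}e^{-2rMn}$, which tends to zero for a suitable constant $M$. Outside this set, at least $n/2$ of the $x_i$ satisfy $\cosh x_i\le2M$. As $S$ is not constant, $|S|<1$ in the open strip. So for fixed $y$, there is $\gamma<1$ such that $|S(y_1-x_i+\frac{i\pi}2)|\le\gamma$ for all these $x_i$. Thus $|\Theta_n(y)|\le\gamma^{n/2}+o(1)$, and $\Theta_n\chi\to0$ by dominated convergence.
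\end{proof}

\begin{theorem}\label{thm:trivial}
If $\kappa=\infty$, the algebra of every double cone is $\Cl1$.
\end{theorem}
\begin{proof}
Let $A\in\A(-r,r)=\M_r'\cap J\M_r'J$. Then $A$ commutes weakly with $W[\Psi_\alpha]$ and with $JW[\Psi_\alpha]J$. These operators and their adjoints leave $\DD$ invariant, so that $A$ also commutes weakly with their product. Hence
\[
 \ip{X_n^\dagger\chi}{A\Om}=\ip\chi{AX_n\Om}\,,\qquad\chi\in\DD\,.
\]
By Lemma~\ref{lem:limit}, the limit of this equation is $\ip\chi\Om\ip\Om{A\Om}=\ip\chi{A\Om}$. So $A\Om\in\Cl\Om$, and since $\Om$ separates $\M_r'$, we have $A\in\Cl1$. As $r$ was arbitrary, the claim follows.
\end{proof}

\section{The existence criterion and examples}\label{sec:criterion}

We can now combine the two previous sections.

\begin{theorem}{\bf (Existence of local observables)}\label{thm:main}
For any $S\in\SF$, the following are equivalent.
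\begin{enumerate}
\item $\delta(\te)=O(e^\te)$ as $\te\to\infty$.
\item The number of zeros of $S$ with $|\re\zeta|\le\te$ is $O(e^\te)$.
\item Modular nuclearity holds at some distance.
\item For some $r>0$, the inclusion $\M_r\subset\M$ is split, i.e., has an intermediate type I factor.
\item The vacuum is cyclic for the algebra of some double cone.
\item The algebra of some double cone is different from $\Cl1$.
\end{enumerate}
If these conditions hold, the local net is asymptotically complete, and its S-matrix multiplies $n$-particle wave functions by $\prod_{i<j}S(|\te_i-\te_j|)$.
\end{theorem}
\begin{proof}
Conditions a) and b) are equivalent by Lemma~\ref{lem:zeros}. The implication a)$\Rightarrow$c) is Theorem~\ref{thm:nuclear}, e)$\Rightarrow$f) is obvious, and f)$\Rightarrow$a) is Theorem~\ref{thm:trivial}. For an inclusion of factors, modular nuclearity implies the split property \cite[Thm.~3.3]{BDL}, which gives c)$\Rightarrow$d).

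For d)$\Rightarrow$e), we follow \cite{Mueger} and \cite[Sec.~2]{L08}, using a single splitting distance $r$. If $\M_t\subset\NN\subset\M_s$ with a type I factor $\NN$, the tensor product decomposition of $\Hil$ defined by $\NN$ shows
\begin{equation}\label{eq:split}
 \A(s,t)=(\M_s\cap\NN')\vee(\NN\cap\M_t')\,.
\end{equation}
Choosing $\M_{2r}\subset\NN\subset\M_r$, we get $\A(0,jr)\subset\A(0,2r)\vee\A(r,jr)$ for $j\ge2$. By induction, the algebra generated by the translates of $\A(0,2r)$ contains all $\A(0,jr)$. Next, an element $A$ of $\bigcap_t\M_t$ satisfies $\|(\Delta^{1/4}A\Om)_n\|\le e^{-tn}\|A\|$ for all $t>0$, by \eqref{eq:Xi}. So this intersection is $\Cl1$, and \eqref{eq:split} with $\M_r\subset\NN\subset\M$ gives $\bigvee_j\A(0,jr)=(\M\cap\NN')\vee\NN=\M$. Since $\Om$ is cyclic for $\M$, the Reeh--Schlieder argument shows that it is cyclic for $\A(s,t)$ whenever $t-s>2r$.

Finally, it is shown in \cite{LS}, extending \cite[Sec.~6]{L08} and without a regularity assumption, that cyclicity of $\Om$ for a double cone algebra implies that the Haag--Ruelle scattering states are total in $\Hil$ and yield the stated S-matrix.
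\end{proof}

The proof shows that the vacuum is cyclic for double cones of radius larger than $2r_0=O(1+\sqrt\kappa)$. We mention three classes of examples.

For regular $S$, Cauchy's estimate shows that $\delta'$ is bounded. So condition a) holds, for either sign of $S(0)$.

For $S(\te)=\pm e^{ia\sinh\te}$, $a>0$, we have $\kappa=a/2$. The model of \cite{GL} in two dimensions therefore does have local observables in large regions. As phase shifts add under multiplication, the same is true for the product of this function with any other $S$ satisfying a).

Both alternatives occur in the family
\[
 S_\gamma(\zeta)=\prod_{j=1}^\infty\frac{\sinh\zeta-s_j}{\sinh\zeta-\bar s_j}\cdot\frac{\sinh\zeta+\bar s_j}{\sinh\zeta+s_j}\,,\qquad s_j=j^\gamma+\frac{i}{j^2}\,,\quad\gamma>0\,.
\]
Since $\sum_j\im s_j<\infty$ and $s_j\to\infty$, the product converges locally uniformly on the closed strip and defines an element of $\SF$. Its number of zeros with $|\re\zeta|\le\te$ grows like $e^{\te/\gamma}$. For $\gamma\ge1$, $S_\gamma$ is thus the scattering function of an asymptotically complete local theory, whereas for $\gamma<1$ all double cone algebras of its model are trivial. Nothing changes if the widths $j^{-2}$ are replaced by any smaller positive numbers.

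\section{Conclusions}\label{sec:conclusions}

We have determined which scalar scattering functions lead to local observables in the construction by wedge-local fields. Unitarity, crossing symmetry and boundedness in the physical strip suffice for localization in wedges. Localization in bounded regions requires exactly one further property, a phase shift of at most linear growth in the Mandelstam variable $s=2+2\cosh\te$.

In Section~\ref{sec:nuclear}, this condition appeared as an exponential bound on the number of Bethe roots below a given energy. Exponential growth of the density of states is familiar from the thermodynamic Bethe ansatz for deformed integrable models \cite{CFLNZ}. Our theorem places the growth rate of the $T\bar T$ phase at the boundary of what local observables permit. We have not tried to optimize the radius $2r_0$, and the smallest size of a region containing observables is not determined here.

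The triviality statement concerns the wedge algebras generated by the Zamolodchikov--Faddeev fields. It excludes any non-trivial net of bounded observables on $\Hil$ which is relatively local to them. We have not proved that every local theory with scattering function $S$ must have these wedge algebras. Such a uniqueness theorem, valid without regularity, would make \eqref{eq:kappa} a model-independent restriction on factorizing S-matrices. It would also be of interest to find the corresponding criterion for matrix-valued S-matrices, where the Bethe equations are replaced by an eigenvalue problem for transfer matrices.

\end{document}
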